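\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\Err}{\operatorname{Err}}

\begin{document}

\title[Spinning necks and ancient ovals]{Nonuniqueness of tangent flows for anisotropic necks and ancient ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniqueness of cylindrical blowups is destroyed by arbitrarily small real analytic perturbations of the area functional. For an open set of surface energies in $\R^3$, there is an open set of embedded spheres whose gradient flow forms, at its first singular time, a type I neckpinch with a continuum of different tangent flows. We also construct ancient ovals with a continuum of tangent flows at $-\infty$. Both results follow from an explicit law of motion for the axis of a neck.
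\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A neck singularity of a flow of surfaces $M_t$ is a point $(x_0,t_0)$ at which the rescaled flows $\lambda(M_{t_0+\lambda^{-2}t}-x_0)$ converge, along some sequence $\lambda\to\infty$, to a shrinking cylinder of multiplicity one. By an ancient oval we mean a compact convex ancient solution with the same behaviour as $\lambda\to0$. Such limits are called tangent flows, and in principle their axis could depend on the sequence. For the mean curvature flow this is excluded by the following theorem \cite{CM}, which also holds at time $-\infty$, see \cite{BL1}.

\begin{theorem}[Colding-Minicozzi]\label{thm_CM}
If one tangent flow of a mean curvature flow at a singular point is a cylinder of multiplicity one, then every tangent flow at that point is the same cylinder.
\end{theorem}

Much of the fine theory of singularities consists of expanding the flow around this one cylinder. In this way, Angenent-Daskalopoulos-Sesum \cite{ADS1,ADS2} proved uniqueness of two-convex ancient ovals, and Du-Haslhofer \cite{DH} proved uniqueness of $\mathrm{SO}(k)\times\mathrm{SO}(n+1-k)$-symmetric ovals, while showing that ovals with less symmetry exist as well. Bamler-Lai \cite{BL2} have since classified all asymptotically cylindrical ancient flows; see also Choi-Du-Zhao \cite{CDZ}. For closed embedded surfaces in $\R^3$, uniqueness of all tangent flows at the first singular time has been announced in \cite{OAI}.

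The proof of Theorem \ref{thm_CM} in \cite{CM} rests on Huisken's monotonicity formula \cite{Hui}, but Bamler-Lai \cite{BL1} found another one by a method that applies to a broad class of parabolic equations. It is thus natural to ask whether this picture survives a small perturbation of the equation. The basic test case is a surface tension that depends on the normal direction, as it does for crystalline materials \cite{ATW}.

An \emph{anisotropy} is a norm $\gamma$ on $\R^3$ that is smooth away from the origin. We only consider anisotropies for which
\[
\delta(\gamma):=\|\gamma-1\|_{C^{20}(S^2)}
\]
is small. The \emph{anisotropic mean curvature flow} is the $L^2$-gradient flow of the energy $\int_M\gamma(\nu)$, namely
\begin{equation}\label{flow}
\partial_tx=-H_\gamma\,\nu,\qquad H_\gamma=\operatorname{div}_M D\gamma(\nu),
\end{equation}
where $\nu$ is the outward unit normal. For every $e\in S^2$ there is an almost round cylinder $\Sigma_e$ with axis $\R e$ such that $\sqrt{-t}\,\Sigma_e$ solves \eqref{flow}. We show that the answer to the above question is negative, and robustly so:

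\begin{theorem}[nonuniqueness of blowups]\label{thm_neck}
There is an open set of anisotropies, which contains real analytic ones arbitrarily close to the Euclidean norm, with the following property. For each $\gamma$ in this set there is a nonempty open set of embedded spheres whose flow \eqref{flow} develops, at its first singular time $t_0$, a type I neck singularity with a continuum of different cylindrical tangent flows. The angle through which the axis has turned at time $t$ is comparable to $\log\log\frac{1}{t_0-t}$ as $t\to t_0$.
\end{theorem}

\begin{theorem}[ovals without a limit axis]\label{thm_oval}
There is an open set of anisotropies, which contains real analytic ones arbitrarily close to the Euclidean norm, for which \eqref{flow} has an ancient oval with a continuum of different cylindrical tangent flows at $-\infty$.
\end{theorem}

The classical examples of nonunique blowups for harmonic maps and their heat flow, due to White \cite{White} and Topping \cite{Topping}, rely on a target metric that is smooth but not analytic. Here the energy is analytic, and the phenomenon is stable under perturbation of both the energy and the initial surface. To our knowledge, these are the first examples of nonunique tangent flows for \eqref{flow}.

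Both theorems come from a law of motion for the axis. Given $e\in S^2$, let $n(\theta)$ run through the unit circle of $e^\perp$, let $\sigma(\theta)$ be the support function of the cross section of $\Sigma_e$, and set $q(\theta)=\langle D\gamma(n(\theta)),e\rangle$. The \emph{drift field} is the vector field on $S^2$ given by
\begin{equation}\label{drift}
\cc(e)=2\Gamma^{-1}\int_0^{2\pi}\Big(\frac{2q'\sigma'}{\sigma}-q\Big)n\,d\theta,\qquad
\Gamma=\int_0^{2\pi}\frac{\sigma+\sigma''}{\sigma}\,n\otimes n\,d\theta .
\end{equation}
For a flow starting at time $-1$ and a base point $(x_0,t_0)$, we consider the renormalized flow
\begin{equation}\label{renorm}
\bar M_\tau=\frac{M_t-x_0}{\sqrt{t_0-t}},\qquad \tau=\log\frac{t_0+1}{t_0-t}.
\end{equation}

\begin{theorem}[drift law]\label{thm_drift}
There is a $\delta_0>0$ with the following significance. Let $\delta(\gamma)\le\delta_0$, let $e_0\in S^2$, and let $a_0>0$ be small enough depending on $\gamma$. Then for all initial surfaces in a nonempty open set of embedded spheres, the flow \eqref{flow} is smooth up to a time $t_0$, with $|A|\le C(t_0-t)^{-1/2}$, and there are a point $x_0$ and functions $e(\tau)\in S^2$ and $a(\tau)>0$, with initial values $e_0$ and $a_0$, such that:
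\begin{itemize}
\item The distance between $\bar M_\tau$ and $\Sigma_{e(\tau)}$ tends to zero in $C^\infty_{\mathrm{loc}}$ as $\tau\to\infty$.
\item For all $\tau\ge0$ we have
\begin{equation}\label{law}
|e'-a\,\cc(e)|\le Ca^2,\qquad 3\le(1/a)'\le5 .
\end{equation}
\end{itemize}
\end{theorem}

Since $a\sim1/\tau$ is not integrable, the axis can only converge to a zero of $\cc$. In particular, anisotropy selects the directions in which these necks can pinch. The mechanism is simple. Where a tube is tapered, its normals are tilted out of the cross section, so two opposite sides move at different speeds and the tube slides sideways. Near a neck the taper is proportional to the distance from the waist, and so the sliding is a rotation.

Let us be clear about the scope of these results. They give no new information about the isotropic flow, for which $\cc=0$. In particular, we do not settle whether compact ovals occur as limit flows of mean curvature flow in higher dimensional Euclidean spaces. They also do not cover the variant of \eqref{flow} with speed $\gamma(\nu)H_\gamma$, for which the analogous computation gives no drift.

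\bigskip

We now describe the proofs. In Section \ref{sec_tubes}, we represent necks by the support functions of their cross sections, in a rotating frame. The linearization at $\Sigma_e$ is not self-adjoint, and its neutral modes form a Jordan block: the quadratic mode feeds into the rotations, with coefficient $\cc(e)$. We then construct two approximate solutions.

In Section \ref{sec_drift}, we show that an actual flow follows them. As no monotonicity formula is available, we control the entire surface at once. We use Gaussian energy estimates in the parabolic region, a barrier in the intermediate region, and the maximum principle for the curvature in the outer region. The unstable modes are removed by choosing the base point. The general scheme, with a shrinking set and topological shooting, goes back to Bricmont-Kupiainen \cite{BK}, Merle-Zaag \cite{MZ} and Angenent-Vel\'azquez \cite{AV}. Moving frames were used for isotropic necks by Gang-Knopf-Sigal \cite{GKS}, Gang-Knopf \cite{GK}, Brendle-Choi \cite{BC} and Bamler-Lai \cite{BL1}. For the stability of isotropic neckpinches see also \cite{CDS,SX}.

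In Section \ref{sec_nonunique}, we study the drift field. To first order in $\delta(\gamma)$ it is the gradient of the Funk transform of $\gamma$. At second order, however, it can have nonzero circulation, and we use this to produce attracting and repelling periodic orbits.

\section{Tubes and their drift}\label{sec_tubes}

In this section we derive the equation for tubes, identify the drift field, and construct the approximate solutions. Throughout, $\delta=\delta(\gamma)\le\delta_0$ is small, $\yy=1+|y|$, and constants $C$ are universal unless indicated otherwise.

\subsection{Standard facts}\label{sec_facts}
Locally, a solution of \eqref{flow} is the graph of a solution of a quasilinear parabolic equation $u_t=a^{ij}(Du)u_{ij}$. For such equations, a gradient bound implies interior bounds for all higher derivatives, and these hold up to the initial time to the extent that the initial data are bounded \cite[Chapter VI]{LSU}. In particular, a closed solution can be continued as long as its curvature stays bounded. Since $H_\gamma\le3/s$ on a sphere of radius $s$, a solution that encloses a ball of radius $s$ still encloses the concentric ball of radius $\sqrt{s^2-6t}$ after time $t$.

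Convexity is preserved by \eqref{flow}, since its level set equation is linear in the Hessian \cite{GGIS}. The boundary of a convex set that contains a ball is locally a Lipschitz graph, so convex solutions stay smooth as long as they enclose a ball.

Finally, write $H_\gamma=\gamma^{ij}A_{ij}$, where $(\gamma^{ij})=D^2\gamma(\nu)$. Differentiating twice and using Simons' identity gives
\[
(\partial_t-\gamma^{ij}\nabla_i\nabla_j)A=A*\nabla A+A*A*A,
\]
with bounded coefficients. In the equation for $|A|^2$, the first term can be absorbed by $-2\gamma^{ij}\langle\nabla_iA,\nabla_jA\rangle$. Hence
\begin{equation}\label{curv}
(\partial_t-\gamma^{ij}\nabla_i\nabla_j)|A|^2\le C_0|A|^4 .
\end{equation}

\subsection{The equation in a moving frame}
Let $n=(\cos\theta,\sin\theta,0)$, $n'=\partial_\theta n$ and $e_3=(0,0,1)$. The \emph{tube} with support function $h(\theta,y)$, where $h+h_{\theta\theta}>0$, is the surface
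\[
X=hn+h_\theta n'+ye_3 .
\]
We have $X_\theta=(h+h_{\theta\theta})n'$ and $X_y=h_yn+h_{y\theta}n'+e_3$. Thus
\[
p=n-h_ye_3
\]
is an outward normal vector, and the covectors $p_\theta/(h+h_{\theta\theta})$ and $e_3$ are dual to $X_\theta$ and $X_y$. Taking the trace of the differential of $D\gamma(p)$, we obtain
\[
H_\gamma=\frac{D^2\gamma(p)(p_\theta,p_\theta)}{h+h_{\theta\theta}}-\gamma_{33}(p)h_{yy}.
\]

For $\omega\perp e_3$ let $\Omega_\omega x=\langle x,e_3\rangle\omega-\langle x,\omega\rangle e_3$. We consider frames $R(\tau)\in\mathrm{SO}(3)$ with $R'=R\Omega_\omega$, so that the axis $e=Re_3$ satisfies $e'=R\omega$. When working in the frame $R$, we write $\gamma$ for $\gamma\circ R$. Since $h_\tau=\langle X_\tau,p\rangle$, any tube contained in $R^{-1}\bar M_\tau$ satisfies
\begin{equation}\label{pde}
h_\tau=F[h]-G[h]\omega,
\end{equation}
where
\begin{align*}
F[h]&=|p|\Big(\gamma_{33}(p)h_{yy}-\frac{D^2\gamma(p)(p_\theta,p_\theta)}{h+h_{\theta\theta}}\Big)+\frac{h-yh_y}{2},\\
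G[h]\omega&=y\langle\omega,n\rangle+\langle\omega,hn+h_\theta n'\rangle h_y .
\end{align*}
The operator $F$ is elliptic. Indeed, its symbol at $(k_\theta,k_y)$ is $|p|D^2\gamma(p)(v,v)$, where $v=k_\theta p_\theta/(h+h_{\theta\theta})+k_ye_3$.

If a function $f$ depends on the frame $R$, we write $\dot f[\omega]$ for its derivative in the direction $R\Omega_\omega$.

\subsection{The neutral mode}
A function $\sigma(\theta)$ satisfies $F[\sigma]=0$ if and only if
\begin{equation}\label{sigma}
\sigma\rho=2\big(\gamma(n)+\gamma(n)''\big),\qquad\text{where }\rho:=\sigma+\sigma''.
\end{equation}
Since $\partial_\theta^2+2$ is invertible on $S^1$, this equation has a unique solution near $\sqrt2$. It depends smoothly on $\gamma$ and $R$, and it defines the cylinder $\Sigma_e$.

Let $\alpha=\gamma_{33}(n)$ and $q=\gamma_3(n)$. By homogeneity we have $q'=D\gamma_3(n)\,n'$ and $q''=D^2\gamma_3(n)(n',n')$. Hence, the linearization of $F$ at $\sigma$ is
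\begin{equation}\label{L}
L=L_0+B\partial_y+\alpha\partial_y^2-\frac y2\partial_y,
\end{equation}
where
\[
L_0v=\frac{\sigma}{2\rho}(v_{\theta\theta}+v)+\frac v2,\qquad Bv=\frac{q''v+2q'v_\theta}{\rho}.
\]
For the Euclidean norm this is the operator
\[
\mathcal L=\partial_y^2-\frac y2\partial_y+\frac12\partial_\theta^2+1,
\]
which is self-adjoint on $\HH=L^2(S^1\times\R,e^{-y^2/4}d\theta dy)$. Its unstable space and its kernel are
\[
\HH_+=\operatorname{span}\{1,y,\cos\theta,\sin\theta\},\qquad
\HH_0=\operatorname{span}\{y^2-2,\,y\cos\theta,\,y\sin\theta\}.
\]
The eigenvalues on $\HH_+$ are at least $1/2$, and the negative ones are at most $-1/2$. Let $c=R^{-1}\cc(Re_3)$ be the drift field \eqref{drift} in the frame $R$.

\begin{lemma}[Jordan block]\label{lem_jordan}
There is a function $\psi=y^2\sigma+y\psi_1(\theta)+\psi_0(\theta)$, depending smoothly on $R$, such that
\begin{equation}\label{jordan}
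L\psi=y\langle c,n\rangle+\dot\sigma[c].
\end{equation}
Its coefficients differ from those of $\sqrt2(y^2-2)$ by $O(\delta)$.
\end{lemma}

\begin{proof}
Since $L_0\sigma=\sigma$, for any $\psi$ of this form we have
\begin{equation}\label{Lpsi}
L\psi=y\Big(2B\sigma+\frac{\sigma}{2\rho}(\psi_1''+\psi_1)\Big)+\big(2\alpha\sigma+B\psi_1+L_0\psi_0\big).
\end{equation}
We can make the first bracket equal to $\langle c,n\rangle$ if and only if
\[
\int\frac\rho\sigma\langle c,n\rangle n\,d\theta=2\int\Big(q''+\frac{2q'\sigma'}{\sigma}\Big)n\,d\theta .
\]
Since $\int q''n\,d\theta=-\int qn\,d\theta$, this is exactly \eqref{drift}. We normalize $\psi_1$ by $\int\psi_1n\,d\theta=0$. Finally, $L_0$ is close to $\frac12\partial_\theta^2+1$ and thus invertible, which determines $\psi_0$.
\end{proof}

\subsection{Approximate solutions}
Let $W(\theta,y)$ be a function that depends on a real parameter $a$ and on the frame $R$. If these move with velocities $a'$ and $\omega$, then the failure of \eqref{pde} is measured by
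\[
\Err[W]=a'\partial_aW+\dot W[\omega]-F[W]+G[W]\omega .
\]

\begin{proposition}[first approximate solution]\label{prop_U}
There are $b\in(\frac72,\frac92)$, a vector $c_2\perp e_3$ and a polynomial $\chi$ of degree at most four in $y$, with coefficients in $C^\infty(S^1)$, all depending smoothly on $R$, such that
\[
U=\sigma+a\psi+a^2\chi
\]
has the following property. If $|a|$ is small, $a'=-ba^2$ and $\omega=ac+a^2c_2$, then
\[
|\Err[U]|\le C|a|^3\yy^6\qquad\text{for }|y|\le|a|^{-1/10}+2 .
\]
\end{proposition}

\begin{proof}
We expand in powers of $a$. The linear term vanishes by \eqref{jordan}. Denoting by $Q$ the quadratic term in the Taylor expansion of $F$ at $\sigma$, the coefficient of $a^2$ vanishes if and only if
\begin{equation}\label{second}
L\chi+b\psi-y\langle c_2,n\rangle-\dot\sigma[c_2]=\dot\psi[c]-Q(\psi)+\langle c,\sigma n+\sigma'n'\rangle\psi_y .
\end{equation}
Let $\mathcal P^{k}$ be the space of polynomials of degree at most four in $y$ with coefficients in $C^{k,1/2}(S^1)$. The left hand side of \eqref{second} is a linear map
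\[
(\mathcal P^2\cap\HH_0^\perp)\times\R\times\R^2\to\mathcal P^0,\qquad(\chi,b,c_2)\mapsto L\chi+b\psi-y\langle c_2,n\rangle-\dot\sigma[c_2].
\]
For the Euclidean norm it is an isomorphism, because $\mathcal L$ has kernel and cokernel $\HH_0$. Hence it is an isomorphism for small $\delta$, and \eqref{second} has a unique solution, which is smooth.

In the Euclidean case the right hand side of \eqref{second} equals $(y^2-2)^2/\sqrt2$. The projection of $(y^2-2)^2$ to $\HH_0$ is $8(y^2-2)$, so $b=4$. In general we thus get $b=4+O(\delta)$. Since $U-\sigma=O(|a|\yy^2)$ is small in the region under consideration, the remaining terms are $O(|a|^3\yy^6)$.
\end{proof}

For $a\neq0$ we set
\[
r=\sqrt{1+2ay^2},\qquad Y=\begin{cases}\Lambda a^{-1/2}&\text{if }a>0,\\ \frac14|a|^{-1/2}&\text{if }a<0,\end{cases}
\]
where $\Lambda$ is a large constant that will be fixed below. Note that $r^2\ge7/8$ for $|y|\le Y$.

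\begin{proposition}[second approximate solution]\label{prop_V}
Let
\[
V=\sigma r+a(y\psi_1+\psi_0).
\]
If $|a|$ is small depending on $\Lambda$, and $|a'|+|\omega-ac|\le Ca^2$, then
\[
|\Err[V]|\le C(\Lambda)a^2\yy^3\qquad\text{for }|y|\le Y .
\]
\end{proposition}

\begin{proof}
Set $u=a(y\psi_1+\psi_0)$. The functions $u$, $u_{\theta\theta}$, $V_y$, $V_{y\theta}$ and $V_{yy}$ are $O(|a|\yy)$, and in particular small. Expanding $F$ to first order in these quantities, we get
\begin{multline*}
F[V]=\frac\sigma2\Big(r-yr_y-\frac1r\Big)+\alpha\sigma r_{yy}+\frac1rB(\sigma r_y+a\psi_1)\\
+\frac{\sigma}{2\rho r^2}(u_{\theta\theta}+u)+\frac{u-yu_y}{2}+O(a^2\yy^2).
\end{multline*}
The first bracket vanishes identically. Using $r_y=2ay/r$, $r_{yy}=2a/r^3$ and $r=1+O(|a|y^2)$, and comparing with \eqref{Lpsi}, we infer that
\[
F[V]=aL\psi+O(a^2\yy^3).
\]
On the other hand,
\[
a'\partial_aV+\dot V[\omega]+G[V]\omega=a\dot\sigma[c]+ay\langle c,n\rangle+O(a^2\yy^2).
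\]
The assertion now follows from \eqref{jordan}.
\end{proof}

\section{The drift law}\label{sec_drift}

In this section we prove Theorem \ref{thm_drift}. We treat both signs of $a$ together: $a>0$ leads to neckpinches, and $a<0$ leads to ovals.

\subsection{Setup}
The constants are chosen in the following order. We fix $\eps\in(0,1)$ with $C_0\eps^2<1$, where $C_0$ is from \eqref{curv}. We then take $\Lambda$ large, $\eta>0$ small, and $\delta_0\le\eta$. Finally, we take $a_*>0$ small, depending on these constants and on $\gamma$. We always have $0<|a|\le a_*$, and $o(1)$ stands for a quantity that tends to zero as $a_*\to0$, uniformly in all other choices. We set $\ell=|a|^{-1/10}$, and fix a cutoff function $\zeta$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

\smallskip
\noindent\emph{Initial surfaces.} Given $e_0=R_0e_3$ and $a_0$ with $0<|a_0|<a_*$, consider the tube with support function
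\[
h^0=V+\zeta(|y|-\ell-2)(U-V),\qquad |y|\le2Y,
\]
where all quantities are evaluated at $(a_0,R_0)$. Observe that
\begin{equation}\label{UV}
U-V=O(a^2\yy^4)\qquad\text{for }|y|\le\ell+3,
\end{equation}
and likewise for derivatives. We close up this tube to a smooth embedded sphere $N$, by modifications in $\{|y|\ge3Y/2\}$.

If $a_0<0$, then $h^0_{yy}=2a_0\sigma r^{-3}+O(|a_0|^{8/5})<0$, so we can take $N$ convex. In this case we set $M_{-1}=R_0N$.

If $a_0>0$, then for $|y|\ge Y$ the tube is locally close to a cylinder of radius comparable to $\Lambda$. So we can arrange that $|A|\le C/\Lambda$ on $N\cap\{|y|\ge Y\}$. In this case we let $M_{-1}$ be any surface whose $C^{12}$-distance from $R_0N$ is less than $a_0^3$.

Let $M_t$ be the maximal smooth solution of \eqref{flow} starting from $M_{-1}$.

\smallskip
\noindent\emph{Base points.} We write $x_0=R_0(z+z_3e_3)$ with $z\perp e_3$, and parametrize the base points $(x_0,t_0)$ by
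\[
\xi=-\frac{t_0}{\sqrt2}-\langle z,n\rangle+2\sqrt2\,a_0z_3\,y\in\HH_+,\qquad\|\xi\|\le2|a_0|^{5/2}.
\]
Here and below, $\|\cdot\|$ is the norm of $\HH$. Each $\xi$ determines a renormalized flow \eqref{renorm}.

\smallskip
\noindent\emph{Motion of the parameters.} Suppose that $R^{-1}\bar M_\tau$ contains a tube $h$ over $\{|y|\le Y\}$. We set
\[
w=h-U,\qquad\hat w=\zeta(|y|-\ell)\,w,\qquad w_+=P_+\hat w,\qquad w_-=\hat w-w_+,
\]
where $P_+$ and $P_0$ are the orthogonal projections to $\HH_+$ and $\HH_0$. We define $\mu_0\in\R$ and $\mu\perp e_3$ by
\[
P_0\hat w=\sqrt2\,\mu_0(y^2-2)+y\langle\mu,n\rangle .
\]
These are smooth functions of $(\tau,a,R,\xi)$. Starting from $(a_0,R_0)$, we let $(a,R)$ evolve by the ordinary differential equation
\begin{equation}\label{ode}
a'=-ba^2+\mu_0,\qquad R'=R\Omega_\omega,\qquad\omega=ac+a^2c_2+\mu .
\end{equation}
The feedback terms $\mu_0$ and $\mu$ will turn the neutral modes into stable ones.

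\begin{definition}[controlled interval]
An interval $I$ with left endpoint $0$ is \emph{controlled} if for all $\tau\in I$ the flow is smooth, the solution of \eqref{ode} exists with $0<|a|\le a_*$, and
\begin{equation}\label{control}
\|h-\sigma r\|_{C^4(\{|y|\le Y\})}\le\eta,\qquad\|w_\pm\|\le|a|^{5/2}.
\end{equation}
\end{definition}

At $\tau=0$, up to an error $O(|a_0|^3)$, we have
\[
h(\theta,y)=(1+t_0)^{-1/2}\Big(h^0\big(\theta,\sqrt{1+t_0}\,y+z_3\big)-\langle z,n\rangle\Big).
\]
Here $|t_0|+|z|\le C|a_0|^{5/2}$ and $|z_3|\le C|a_0|^{3/2}$. By Taylor expansion and Lemma \ref{lem_jordan}, for $|y|\le\ell+1$ we get
\[
w=\xi+O\big((\delta+|a_0|^{1/2})|a_0|^{5/2}\yy^4\big).
\]
Moreover, $|h-h^0|\le C(\Lambda)|a_0|^{5/2}\yy$ for $|y|\le5Y/4$. Together with \eqref{UV}, this shows that at $\tau=0$ we have
\begin{align}
\|\hat w-\xi\|&\le\tfrac12|a_0|^{5/2},\label{init1}\\
|h-V|&<|a_0|^{7/4}|y|^3\quad\text{for }1\le|y|\le Y,\label{init2}\\
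\|h-\sigma r\|_{C^{11}(\{|y|\le5Y/4\})}&=o(1).\label{init3}
\end{align}

\subsection{Parabolic region}
We begin with the Gaussian energy estimates.

\begin{proposition}[parabolic region]\label{prop_parabolic}
On a controlled interval we have
\begin{equation}\label{speeds}
3\le(1/a)'\le5,\qquad|\omega-ac|\le Ca^2 .
\end{equation}
Moreover, for either sign, at any time when $\|w_\pm\|=|a|^{5/2}$ we have
\begin{equation}\label{transverse}
\pm\frac{d}{d\tau}\big(|a|^{-5/2}\|w_\pm\|\big)>0 .
\end{equation}
\end{proposition}

\begin{proof}
Since $|\mu_0|+|\mu|\le C|a|^{5/2}$, the estimates \eqref{speeds} follow from \eqref{ode}. By \eqref{pde} and \eqref{ode}, we have
\begin{multline*}
w_\tau=F[h]-F[U]-(G[h]-G[U])\omega\\
-\big(\mu_0\partial_aU+G[U]\mu+\dot U[\mu]\big)-\Err[U],
\end{multline*}
where $\Err[U]$ is the quantity estimated in Proposition \ref{prop_U}.

For $|y|\le\ell+2$, both $h$ and $U$ are $C\eta$-close to $\sqrt2$ in $C^4$. Hence, the terms in the first line equal $\mathcal Lw+\mathcal Ew$, where $\mathcal E$ is a linear second order operator whose coefficients are bounded by $C\eta$ in $C^2$. We extend these coefficients to $S^1\times\R$ by cutting them off. By Lemma \ref{lem_jordan}, the bracket in the second line equals
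\[
P_0\hat w+O\big((\delta+|a|)\|\hat w\|\yy^4\big).
\]
The terms that arise from differentiating the cutoff function are bounded by $C\ell$ and supported in $\{\ell\le|y|\le\ell+1\}$, so their norm is less than $|a|^3$. It follows that
\begin{equation}\label{what}
\hat w_\tau=(\mathcal L-P_0)\hat w+\mathcal E\hat w+\mathcal R,\qquad\|\mathcal R\|\le C\eta\|\hat w\|+C|a|^3 .
\end{equation}

Let $\|f\|_1^2=\|f\|^2+\|f_y\|^2+\|f_\theta\|^2$. Integration by parts gives $\|yf\|\le C\|f\|_1$, and consequently
\[
|\langle\mathcal Ef,f\rangle|\le C\eta\|f\|_1^2 .
\]
For $g\in\HH_+$, integrating by parts twice in the first term, we also get
\[
|\langle\mathcal Ef,g\rangle|+|\langle\mathcal Eg,f\rangle|\le C\eta\|f\|\|g\| .
\]
On $\HH_+^\perp$ we have $\langle(\mathcal L-P_0)f,f\rangle\le-\frac12\|f\|^2$. Combined with
\[
\langle\mathcal Lf,f\rangle=\|f\|^2-\|f_y\|^2-\tfrac12\|f_\theta\|^2,
\]
this yields $\langle(\mathcal L-P_0)f,f\rangle\le-\frac1{10}\|f\|_1^2$ for $f\perp\HH_+$. Thus, taking the inner product of \eqref{what} with $w_\pm$, for $\eta$ small we obtain
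\begin{align*}
\tfrac12\tfrac{d}{d\tau}\|w_+\|^2&\ge\tfrac12\|w_+\|^2-\big(C\eta\|\hat w\|+C|a|^3\big)\|w_+\|,\\
\tfrac12\tfrac{d}{d\tau}\|w_-\|^2&\le-\tfrac1{20}\|w_-\|^2+\big(C\eta\|\hat w\|+C|a|^3\big)\|w_-\| .
\end{align*}
Since $\|\hat w\|\le2|a|^{5/2}$ and $|a'|\le5a^2$, this implies \eqref{transverse}.
\end{proof}

By interpolation, the bounds \eqref{control} imply that for every fixed $y_*$ we have
\begin{equation}\label{sup}
\sup_{|y|\le y_*}|w|\le C(y_*)\|\hat w\|^{4/5}\le C(y_*)a^2 .
\end{equation}

\subsection{Intermediate region}
Next, we propagate \eqref{sup} outwards.

\begin{proposition}[intermediate region]\label{prop_inter}
On a controlled interval we have
\[
\|h-\sigma r\|_{C^3(\{|y|\le4Y/5\})}=o(1).
\]
\end{proposition}

\begin{proof}
By \eqref{speeds} and Proposition \ref{prop_V}, the function $v=h-V$ satisfies
\[
|v_\tau-\mathcal Mv|\le C(\Lambda)a^2\yy^3\qquad\text{for }|y|\le Y,
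\]
where $\mathcal M$ is the average of the linearizations of $F-G\omega$ along the segment from $V$ to $h$. This operator is elliptic. On functions that depend only on $y$, it acts by
\[
\mathcal Mf=m_2f_{yy}+\Big(m_1-\frac y2\Big)f_y+m_0f,
\]
where, thanks to \eqref{control} and $r^2\ge7/8$, we have
\[
|m_1|+|m_2|\le C,\qquad m_0\le\frac12+\frac{1+C\eta}{2r^2}+o(1)\le\frac65 .
\]
Consider the barrier
\[
W=|a|^{7/4}|y|^3+2\eta e^{|y|-Y}.
\]
Fix a large enough universal constant $y_*$. Since $a'/a$ and $Y'$ are $o(1)$, for $y_*\le|y|\le Y$ we compute
\begin{align*}
W_\tau-\mathcal MW&\ge\Big(\frac32-\frac65-\frac{C}{y_*}-o(1)\Big)|a|^{7/4}|y|^3+2\eta\Big(\frac{|y|}2-C\Big)e^{|y|-Y}\\
&>C(\Lambda)a^2\yy^3 .
\end{align*}
The inequality $|v|<W$ holds at $\tau=0$ by \eqref{init2}, at $|y|=y_*$ by \eqref{sup} and \eqref{UV}, and at $|y|=Y$ by \eqref{control}. Looking at a first touching point, we infer that it holds for $y_*\le|y|\le Y$ throughout the interval.

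In particular, $|v|\le\Lambda^3|a|^{1/4}+o(1)=o(1)$ for $y_*\le|y|\le9Y/10$. By \eqref{sup} and \eqref{UV}, we also have $|v|=o(1)$ for $|y|\le y_*$. Since $V-\sigma r=o(1)$, the assertion follows by interpolation with \eqref{control}.
\end{proof}

\subsection{Outer region}
Let $O_\tau$ be the complement in $\bar M_\tau$ of the tube over $\{|y|<Y\}$.

\begin{proposition}[outer region]\label{prop_outer}
Suppose $a_0>0$. On a controlled interval we have $|A|<\eps$ and $|X|\ge Y$ on $O_\tau$. In particular, $|A|\le C$ on all of $\bar M_\tau$.
\end{proposition}

\begin{proof}
By construction and by \eqref{control}, at $\tau=0$ and along $\partial O_\tau$ we have $|X|>Y$ and
\[
|A|\le C(\Lambda^{-1}+\eta)<\eps .
\]
By \eqref{curv}, the renormalized curvature satisfies
\[
(\partial_\tau-\gamma^{ij}\nabla_i\nabla_j)|A|^2\le-|A|^2+C_0|A|^4 .
\]
The right hand side is negative where $|A|=\eps$, so this value cannot be reached at an interior point either. Next, points of $O_\tau$ move with velocity $\frac12X-H_\gamma\nu$, so $\frac{d}{d\tau}|X|\ge\frac12|X|-C$. As $Y$ is large and $Y'=o(1)$, the value $|X|=Y$ cannot be reached.
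\end{proof}

To improve the first bound in \eqref{control} up to the boundary, we use the following lemma.

\begin{lemma}[persistence of cylinders]\label{lem_persist}
Let $M^i_t$, $t\in[-1,t_i]$, be closed solutions of \eqref{flow}, where $t_i\to t_\infty\in[-1,-\exp(-1)]$. Assume that they are convex or have uniformly bounded curvature. Suppose that $M^i_{-1}$ converges in the pointed $C^2$ sense to $\lambda\Sigma_e$, where $\lambda^2\ge3/4$. If $t_\infty=-1$, suppose that it converges in $C^{10}$. Then $M^i_{t_i}$ converges in the pointed $C^6$ sense to $(\lambda^2-1-t_\infty)^{1/2}\Sigma_e$.
\end{lemma}

\begin{proof}
Near each point of the limit cylinder, the flows are graphs with uniformly bounded gradient, on a ball and a time interval whose sizes do not depend on the point. This is clear if the curvature is bounded. In the convex case it holds because the flows enclose a ball of definite size for a definite time.

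By the estimates from Section \ref{sec_facts}, a subsequence converges to a complete solution with initial condition $\lambda\Sigma_e$. For a short time, this solution is a bounded graph with bounded gradient over the shrinking cylinder. The graph function vanishes initially, and solves a linear parabolic equation with bounded coefficients. So it vanishes by the maximum principle. Since $\lambda^2-1-t_\infty\ge1/10$, we reach $t_\infty$ by repeating this argument finitely many times.
\end{proof}

\begin{proposition}[improvement]\label{prop_improve}
On a controlled interval we have
\[
\|h-\sigma r\|_{C^4(\{|y|\le Y\})}\le\eta/2 .
\]
\end{proposition}

\begin{proof}
Otherwise, there is a sequence of examples with $a_*\to0$, in which the estimate fails at times $\tau_i$ and heights $|y_i|\le Y(\tau_i)$. Let $s_i=\min\{\tau_i,1\}$. By \eqref{speeds}, on $[\tau_i-s_i,\tau_i]$ the parameter $a$ changes by a factor $1+o(1)$, and the frame changes by $O(|a|)$. The latter displaces the points of the tube by $O(|a|Y)=o(1)$.

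Consider the solutions of \eqref{flow} whose slice at time $-1$ is $\bar M_{\tau_i-s_i}$, translated so that the point of the axis at height $\exp(-s_i/2)y_i$ becomes the origin. They are convex if $a_0<0$, and have bounded curvature up to time $t_i=-\exp(-s_i)$ if $a_0>0$, by Proposition \ref{prop_outer}. After passing to a subsequence, $s_i\to s$, $a(\tau_i)y_i^2\to\kappa$, and the initial slices converge to $\lambda\Sigma_e$ for some $e$, where
\[
\lambda^2=1+2\kappa\exp(-s).
\]
Indeed, if $s_i=1$ this holds in $C^2$ by Proposition \ref{prop_inter}, because $\exp(-1/2)<4/5$. If $s_i<1$, it holds in $C^{10}$ by \eqref{init3}.

By Lemma \ref{lem_persist}, near height $y_i$ the surfaces $\bar M_{\tau_i}$ converge in $C^6$ to $\Sigma_e$ scaled by the factor
\[
\exp(s/2)\big(\lambda^2-1+\exp(-s)\big)^{1/2}=(1+2\kappa)^{1/2}=\lim r(y_i).
\]
Thus $h-\sigma r\to0$ in $C^4$ near height $y_i$, which is a contradiction.
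\end{proof}

\subsection{Conclusion of the proof}
It remains to choose the base point.

\begin{proposition}[good base point]\label{prop_base}
There is a $\xi$ with the following property. If $a_0>0$, then $[0,\infty)$ is controlled. If $a_0<0$, then there is a controlled interval $[0,\tau_1]$ with $a(\tau_1)=-a_*$.
\end{proposition}

\begin{proof}
Suppose not. We assign an exit time $\tau(\xi)$ to each $\xi$. If $\|w_+(0)\|\ge|a_0|^{5/2}$, we set $\tau(\xi)=0$. Otherwise, by \eqref{init1} and \eqref{init3}, there is a maximal controlled interval, and we let $\tau(\xi)$ be its right endpoint. It is finite, by our assumption if $a_0>0$, and by \eqref{speeds} if $a_0<0$.

The flow is smooth up to and beyond $\tau(\xi)$. For $a_0>0$ this follows from Proposition \ref{prop_outer}, and for $a_0<0$ it holds because the flow is convex and encloses a ball. By \eqref{speeds} and our assumption, we have $0<|a|<a_*$ at time $\tau(\xi)$. By Proposition \ref{prop_improve} and \eqref{transverse}, the bounds for $h-\sigma r$ and $w_-$ in \eqref{control} are strict on the whole interval. Hence
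\[
\|w_+\|=|a|^{5/2}\qquad\text{at time }\tau(\xi),
\]
and by \eqref{transverse} this is the first time at which equality holds, and the crossing is transversal.

It follows that $\tau(\xi)$ is continuous. Thus $\xi\mapsto w_+(\tau(\xi))/\|w_+(\tau(\xi))\|$ is a continuous map from a ball in $\HH_+$ to the unit sphere. By \eqref{init1}, on the boundary of the ball we have $\tau(\xi)=0$, and the map is homotopic to $\xi\mapsto\xi/\|\xi\|$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_drift}]
We apply Proposition \ref{prop_base} with $a_0>0$. The flow is smooth on $[-1,t_0)$, and the type I bound follows from Proposition \ref{prop_outer}. Setting $e=Re_3$, the estimates \eqref{law} are just \eqref{speeds}. In particular, $a\to0$ as $\tau\to\infty$. By Proposition \ref{prop_outer}, inside the ball of radius $Y\to\infty$ the surface $\bar M_\tau$ consists only of the tube. By \eqref{sup} and the interior estimates, $h-\sigma\to0$ in $C^\infty_{\mathrm{loc}}$. This proves the theorem.
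\end{proof}

\section{Nonuniqueness}\label{sec_nonunique}

In this last section we find anisotropies for which the drift field has a periodic orbit, and deduce Theorem \ref{thm_neck} and Theorem \ref{thm_oval}. We denote by $\varphi$ the longitude on $S^2$, and by $\mathcal A_s=\{x\in S^2:|x_3|\le s\}$ a band around the equator.

\begin{proposition}[periodic drift]\label{prop_cycle}
For either sign $\pm$, there are real analytic anisotropies $\gamma$, arbitrarily close to the Euclidean norm, such that for some $s\in(0,1)$:
\begin{itemize}
\item $\pm\cc$ points strictly into $\mathcal A_s$ along $\partial\mathcal A_s$,
\item $d\varphi(\cc)>0$ on $\mathcal A_s$.
\end{itemize}
\end{proposition}

\begin{proof}
We define $\gamma$ by its restriction to $S^2$, which we take to be $1+g$ with
\[
g=\epsilon(\kappa x_3^2+g_1)+\epsilon^2g_2,
\]
where
\[
g_1=2(4x_3^2-1)(x_1^2-x_2^2)+4(16x_3^4-12x_3^2+1)x_1x_2 .
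\]
The constant $\kappa$, the even polynomial $g_2(x_1,x_2)$ and the small number $\epsilon>0$ will be chosen in this order. Since $\gamma$ is invariant under $x_3\mapsto-x_3$, the field $\cc$ is tangent to the equator, and at points of the equator the horizontal direction is an eigendirection of $\Gamma$.

\smallskip
\noindent\emph{Normal component.} Consider the Funk transform $\Phi(e)=\int_{S^2\cap e^\perp}g$. Moving $e$ with velocity $v$ moves $n$ with velocity $-\langle n,v\rangle e$, so $\nabla\Phi=-\int qn\,d\theta$. Since $q$, $\sigma'$ and $\Gamma-\pi I$ are $O(\epsilon)$, it follows from \eqref{drift} that
\[
\cc=\tfrac2\pi\nabla\Phi+O(\epsilon^2)\qquad\text{in }C^1 .
\]
The Funk transform of $x_3^2$ is $\pi(1-x_3^2)$. Hence, if $\pm\kappa$ is large and $\epsilon$ is small, then along the equator the vertical component of $\pm\cc$ has negative derivative in the vertical direction. This gives the first property for all small $s$.

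\smallskip
\noindent\emph{Tangential component.} Let $u=(\cos\varphi,\sin\varphi,0)$ and $e=(-\sin\varphi,\cos\varphi,0)$. As $\varphi$ increases, $e$ moves along the equator in the direction $-u$. We parametrize the circle orthogonal to $e$ by
\[
n=\sin\theta\,u+\cos\theta\,(0,0,1),
\]
and view $g$ as a function of $(\theta,\varphi)$. Then $q=g_\varphi/\sin\theta$, and
\[
g_1=f_1(\theta)\cos2\varphi+f_2(\theta)\sin2\varphi,
\]
where
\[
f_1=\cos2\theta-\cos4\theta,\qquad f_2=\cos4\theta-\cos6\theta .
\]
By \eqref{sigma}, we have $\sigma=\sqrt2(1+Kg)+O(\epsilon^2)$, where $K=(\partial_\theta^2+2)^{-1}(\partial_\theta^2+1)$ multiplies $\cos j\theta$ by $(j^2-1)/(j^2-2)$. Thus $\langle\cc,u\rangle$ is a positive multiple of
\begin{equation}\label{J}
J(\varphi)=-\frac{d}{d\varphi}\int_0^{2\pi}g\,d\theta+2\int_0^{2\pi}\sin\theta\;q'\,(Kg)'\,d\theta+O(\epsilon^3).
\end{equation}
Since $f_1$ and $f_2$ have mean zero, only $g_2$ contributes to the first term. To evaluate the second term, we set
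\[
b_{ij}=\int_0^{2\pi}(f_i'-f_i\cot\theta)(Kf_j)'\,d\theta .
\]
Using $q=2\epsilon(f_2\cos2\varphi-f_1\sin2\varphi)/\sin\theta+O(\epsilon^2)$, we see that it equals
\[
\epsilon^2\big(2(b_{21}-b_{12})+T(\varphi)\big)+O(\epsilon^3),
\]
where $T$ is a linear combination of $\cos m\varphi$ and $\sin m\varphi$ with $m\in\{2,4\}$, whose coefficients depend on $\kappa$. Now,
\begin{align*}
f_1'-f_1\cot\theta&=-3\sin2\theta+3\sin4\theta,&(Kf_1)'&=-3\sin2\theta+\tfrac{30}7\sin4\theta,\\
f_2'-f_2\cot\theta&=-5\sin4\theta+5\sin6\theta,&(Kf_2)'&=-\tfrac{30}7\sin4\theta+\tfrac{105}{17}\sin6\theta .
\end{align*}
Hence $b_{21}=-\frac{150}7\pi$ and $b_{12}=-\frac{90}7\pi$.

Finally, the real and imaginary parts of $(x_1+ix_2)^m$ are $\sin^m\theta\cos m\varphi$ and $\sin^m\theta\sin m\varphi$, and $\int\sin^m\theta\,d\theta\neq0$ for $m\in\{2,4\}$. So we can choose $g_2$ as a combination of these polynomials such that the first term of \eqref{J} equals $-\epsilon^2T$. We conclude that
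\[
J(\varphi)=-\tfrac{120}{7}\pi\epsilon^2+O(\epsilon^3)<0 .
\]
Thus $d\varphi(\cc)>0$ along the equator, and hence on $\mathcal A_s$ for small $s$.
\end{proof}

Since $\cc$ depends continuously on $\gamma$, both properties persist in a neighborhood of each of these anisotropies. We can now prove the main theorems.

\begin{proof}[Proof of Theorem \ref{thm_neck}]
Let $\gamma$ satisfy $\delta(\gamma)<\delta_0$ and the two properties from Proposition \ref{prop_cycle} with the sign $+$. We apply Theorem \ref{thm_drift} with $e_0$ on the equator. For $a_0$ small enough, the equation
\[
e'=a\big(\cc(e)+O(a)\big)
\]
shows that $e(\tau)$ never leaves $\mathcal A_s$, and that $\frac{d}{d\tau}\varphi(e(\tau))$ is comparable to $a(\tau)$, with constants depending on $\gamma$. As $a$ is comparable to $1/\tau$ for large $\tau$, the angle $\varphi(e(\tau))$ is comparable to $\log\tau$, and thus to $\log\log\frac1{t_0-t}$.

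In particular, the axis crosses any given meridian at a sequence of times $\tau_i\to\infty$. Along a subsequence, $e(\tau_i)$ converges to a point $e_\infty\in\mathcal A_s$ on this meridian. Since $e'\to0$, the corresponding rescalings of the flow converge smoothly to $\sqrt{-t}\,\Sigma_{e_\infty}$. The meridian was arbitrary, so there is a continuum of different tangent flows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_oval}]
Let $\gamma$ satisfy $\delta(\gamma)<\delta_0$ and the two properties from Proposition \ref{prop_cycle} with the sign $-$. We fix $a_*$ small, and apply Proposition \ref{prop_base} with $e_0$ on the equator and a sequence $a_0\to0$ of negative numbers. As above, the axes remain in $\mathcal A_s$, and $-\frac{d}{d\tau}\varphi(e(\tau))$ is comparable to $|a|$.

We translate and rescale these convex flows so that the base point is the origin, and the controlled interval ends at $\tau=0$, corresponding to $t=-1$. By \eqref{speeds}, the lengths of the intervals tend to infinity, and on them
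\[
a_*^{-1}+3|\tau|\le|a(\tau)|^{-1}\le a_*^{-1}+5|\tau| .
\]
By \eqref{control}, the renormalized surfaces enclose a fixed ball. Moreover, since $r(\pm Y)^2=7/8$, we have
\[
h(\theta,\pm Y)\le h(\theta,0)-\tfrac1{20}.
\]
The support function of the cross sections of a convex body is concave in $y$, so the diameter of $\bar M_\tau$ is at most $CY(\tau)$.

Consequently, a subsequence converges smoothly to a compact convex ancient solution, and the functions $a$ and $R$ converge locally uniformly. The estimates \eqref{control} and \eqref{sup} pass to the limit. Hence, the distance between $\bar M_\tau$ and $\Sigma_{e(\tau)}$ tends to zero in $C^\infty_{\mathrm{loc}}$ as $\tau\to-\infty$. Since $\int_{-\infty}^0|a|\,d\tau=\infty$, the axis crosses every meridian at arbitrarily negative times, while staying in $\mathcal A_s$. As in the previous proof, this yields a continuum of different tangent flows at $-\infty$.
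\end{proof}

\begin{thebibliography}{GGIS91}

\bibitem[ADS19]{ADS1} S.~Angenent, P.~Daskalopoulos, N.~Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).

\bibitem[ADS20]{ADS2} S.~Angenent, P.~Daskalopoulos, N.~Sesum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

\bibitem[ATW93]{ATW} F.~Almgren, J.~Taylor, L.~Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).

\bibitem[AV97]{AV} S.~Angenent, J.~Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).

\bibitem[BC19]{BC} S.~Brendle, K.~Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. 217 (2019).

\bibitem[BK94]{BK} J.~Bricmont, A.~Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).

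\bibitem[BL25a]{BL1} R.~Bamler, Y.~Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.

\bibitem[BL25b]{BL2} R.~Bamler, Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[CDS26]{CDS} K.~Choi, P.~Daskalopoulos, N.~Sesum, \emph{Formation and structural stability of nondegenerate neckpinches}, arXiv:2609.08112.

\bibitem[CDZ26]{CDZ} B.~Choi, W.~Du, Z.~Zhao, \emph{Classification of ancient ovals in higher dimensional mean curvature flow}, arXiv:2601.09441.

\bibitem[CM15]{CM} T.~Colding, W.~Minicozzi, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[DH21]{DH} W.~Du, R.~Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv preprint, 2021.

\bibitem[GGIS91]{GGIS} Y.~Giga, S.~Goto, H.~Ishii, M.-H.~Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991).

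\bibitem[GK15]{GK} Z.~Gang, D.~Knopf, \emph{Universality in mean curvature flow neckpinches}, Duke Math. J. 164 (2015).

\bibitem[GKS18]{GKS} Z.~Gang, D.~Knopf, I.~M.~Sigal, \emph{Neckpinch dynamics for asymmetric surfaces evolving by mean curvature flow}, Mem. Amer. Math. Soc. 253 (2018).

\bibitem[Hui90]{Hui} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[LSU68]{LSU} O.~Ladyzhenskaya, V.~Solonnikov, N.~Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem[MZ97]{MZ} F.~Merle, H.~Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).

\bibitem[Ope26]{OAI} OpenAI, \emph{Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow}, preprint, 2026.

\bibitem[SX26]{SX} A.~Sun, J.~Xue, \emph{Mean curvature flows with cylindrical singularities II: stability and genericity}, arXiv:2609.19390.

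\bibitem[Top04]{Topping} P.~Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).

\bibitem[Whi92]{White} B.~White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. 26 (1992).

\end{thebibliography}

\end{document}
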